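# Local integrality of modular data and finiteness of near-group fusion categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every finite group $G$ there are only finitely many near-group fusion categories with group $G$. More generally, we prove rank-finiteness for fusion categories whose irrational Frobenius–Perron dimensions are rational multiples of one another. Unitarity is not assumed, and the bounds are computable. The main tool is a new integrality theorem for arbitrary modular categories: if $T^m$ has order prime to $p$, then $ST^mS^{-1}$ is $p$-integral.

## 1. Introduction

All fusion categories are over $\mathbb C$. For a finite group $G$ and an integer $\ell\ge0$, the near-group fusion ring $R(G,\ell)$ has basis $G\cup\{\rho\}$, with
$$g\rho=\rho g=\rho,\qquad \rho^2=\ell\rho+\sum_{g\in G}g .$$
The central problem of Schopieray's paper [S1] is to bound, for fixed $G$, the levels $\ell$ at which $R(G,\ell)$ is the Grothendieck ring of a fusion category. It is a basic case of Ostrik's question [O1] whether there are only finitely many fusion categories of each rank.

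### Previous results

If $R(G,\ell)$ is categorifiable and $\ell\ge n=|G|$, then $G$ is abelian and $\ell=kn$ for an integer $k$ [O2, Theorem A.6]. Examples with $k=1$ exist for all products of two cyclic groups, by Radchenko and Wheeler [RW]. The categorifiable levels have been determined for the following abelian groups:

- $C_1$ and $C_2$, by Ostrik [O1, O2];
- $C_3$, by Larson [L];
- elementary abelian $2$-groups, by Schopieray [S1];
- $C_4$, by Meng and Yu [MY];
- certain groups of square order and large $2$-rank, such as $C_4\times C_2^{2j}$ with $j\ge2$, by Schopieray, Wang and Yu [SWY].

For general abelian $G$, the strongest restrictions we know are in [SWY]. If $n$ is odd, then $k$ is even or $1$. Moreover $k^2\mathfrak f\le n(k^2n+4)$, where $\mathfrak f$ is the conductor of $\mathbb Q(\sqrt{n(k^2n+4)})$. These conditions leave infinite families given by Pell equations, for example $k=6,96,1530,\dots$ for $G=C_7$.

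Rank-finiteness is known for weakly integral categories [ENO], modular categories [BNRW], braided categories [JMNR], and pivotal categories of rank at most four [O1, O2, DPP].

### New results

**Theorem A.** *There is a computable function $\ell_0$ such that, for every finite group $G$, the ring $R(G,\ell)$ is not categorifiable when $\ell>\ell_0(|G|)$. In particular, there are only finitely many near-group fusion categories with a given group of invertible objects.*

Call a fusion category *commensurable* if any two irrational Frobenius–Perron dimensions of simple objects have rational ratio.

**Theorem B.** *The Frobenius–Perron dimension of a commensurable fusion category is bounded by a computable function of its rank. Hence there are only finitely many commensurable fusion categories of each rank.*

The second sentence follows from the first by Ocneanu rigidity [ENO, Theorem 2.28]. Theorem A follows from Theorem B because $\ell\le\operatorname{FPdim}\rho$.

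Theorem B also covers all the two-dimension fusion rings of [S1]. In particular, each finite group is the group of invertible objects of only finitely many generalized near-group (quadratic) categories. This class includes the Haagerup–Izumi categories of arbitrary multiplicity.

An algebraic number is *$p$-integral* if it is integral at every prime above $p$. Our main tool is the following theorem.

**Theorem C.** *Let $S$ and $T=\operatorname{diag}(\theta_X)$ be the modular matrices of a modular category, and let $p$ be a prime. If $T^m$ has order prime to $p$, then every entry of $ST^mS^{-1}$ is $p$-integral.*

For the Drinfeld double of a finite group $\Gamma$, the $(\mathbf 1,\mathbf 1)$ entry of this matrix is $\#\{g\in\Gamma:g^m=1\}/|\Gamma|$. So Theorem C extends Frobenius's theorem that this count is divisible by $|\Gamma|_p$ whenever $|\Gamma|_p$ divides $m$. Categorical versions of Frobenius's theorem were proposed by Shimizu [Sh].

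The bounds we obtain are very large. We do not prove the bound $\ell<p^2$ for $G=C_p$ conjectured in [S1].

### Method

The dimension vector of the Drinfeld center is fixed by a projection $H$ attached to the prime $2$. Theorem C shows that each row of $H$ has boundedly many nonzero entries, although we have no bound on the rank of the center. This gives linear relations of bounded length among the dimensions. We analyze them by a variant of Landau's argument for sums of unit fractions. A primitive prime divisor then forces an impossible identity between two Gauss sums.

Reducing traces of rotations modulo $p$ is an idea from the proofs of Cauchy's theorem in [KSZ, BNRW]. Comparing first and second indicators through $\zeta\mapsto\zeta^2$, when the twists have odd order, appears in [S1, §4.3] and [SWY].

## 2. Standard facts

Let $\mathcal D$ be a modular category with dimensions $d_X$ and twists $\theta_X$. Sums over objects always run over isomorphism classes of simple objects. Put
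$$S_{XY}=\frac{\operatorname{Tr}(c_{Y,X^*}c_{X^*,Y})}{\sqrt{\dim\mathcal D}},\qquad s_X=S_{X\mathbf 1}=\frac{d_X}{\sqrt{\dim\mathcal D}},\qquad \tau_j(\mathcal D)=\sum_X d_X^2\theta_X^j .$$
Let $N$ be the order of $T$. The matrix $S$ is symmetric and unitary, and $\overline{S_{XY}}=S_{X^*Y}$. We have $|\tau_1|^2=\dim\mathcal D$, and $STS=\xi\,T^{-1}ST^{-1}$ with $|\xi|=1$. See [EGNO, Chapter 8].

**(F1) Verlinde formula.** The fusion matrices $(L_V)_{XY}=[V\otimes Y:X]$ form a basis of the algebra of matrices diagonalized by $S$. The eigenvalue of $L_V$ on column $Z$ of $S$ is $\overline{S_{VZ}}/s_Z$. Hence each $S_{VZ}/s_Z$ is an algebraic integer. So is $1/s_Z$, since $s_Z^{-2}=\sum_V|S_{VZ}/s_Z|^2$.

**(F2) Congruence property** [NS, Proposition 5.7 and Theorem 6.8]. The entries of $\sqrt{\dim\mathcal D}\,S$ lie in $\mathbb Z[\zeta_N]$. The assignment
$$\mathfrak s=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\mapsto S,\qquad \mathfrak t=\begin{pmatrix}1&1\\0&1\end{pmatrix}\mapsto T$$
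defines a projective representation of $\mathrm{SL}_2(\mathbb Z/N)$.

**(F3) Galois symmetry** [CG; DLN, Theorem II]. Each automorphism $\sigma$ of $\mathbb Q^{\rm ab}$ determines a permutation $\hat\sigma$ of the simple objects such that
$$\sigma(S_{XY})=\pm S_{\hat\sigma X,Y},\qquad \theta_{\hat\sigma X}=\theta_{\hat\sigma\mathbf 1}\,\sigma^2(\theta_X).$$
The sign depends only on $\sigma$ and $X$. If $\mathcal D=\mathcal Z(\mathcal C)$ for a spherical fusion category $\mathcal C$, then $\tau_1=\sqrt{\dim\mathcal D}=\dim\mathcal C$ and $\theta_{\hat\sigma\mathbf 1}=1$.

**(F4) Cauchy theorem** [BNRW, Theorem 3.9]. The numbers $N$ and $\dim\mathcal D$ have the same prime ideal divisors in $\mathbb Z[\zeta_N]$.

**(F5) Generalized indicators** [NS, §2 and Corollary 5.6]. Let $\mathcal C$ be spherical, let $F:\mathcal Z(\mathcal C)\to\mathcal C$ be the forgetful functor, and let $S,\theta$ refer to $\mathcal Z(\mathcal C)$. For simple $X\in\mathcal Z(\mathcal C)$, simple $V\in\mathcal C$ and $m\ge1$, the number
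$$\nu_m^X(V)=\sum_Z S_{XZ}\,\theta_Z^m\,[F(Z):V]$$
is the trace of an operator $R$ on $\operatorname{Hom}(F(X),V^{\otimes m})$ with $R^m=\theta_X^{-1}\,\mathrm{id}$.

We also need (F5) when $\mathcal C=\mathcal D$ is itself modular. Then $\mathcal Z(\mathcal D)=\mathcal D\boxtimes\mathcal D^{\rm rev}$ has modular data $S\otimes\bar S$ and $T\otimes\bar T$. Index its simple objects as $X\boxtimes Y^*$, so that vectors become matrices. The modular matrices then act by conjugation, and the vector $([F(Z):V])_Z$ becomes $L_V$. This gives the following statement.

**(F5′)** The entry $(ST^mL_VT^{-m}S^{-1})_{XY}$ is the trace of an operator $R$ with $R^m=\theta_Y/\theta_X$, acting on a space of dimension $(L_V^m)_{XY}$.

## 3. Proof of Theorem C

Write $N=N_pN_{p'}$, where $N_p$ is the $p$-part of $N$. Choose a power $Q>1$ of $p$ with
$$Q\equiv0\pmod{N_p},\qquad Q\equiv1\pmod{N_{p'}}.$$
Put
$$U=ST^QS^{-1},\qquad W=T^QST^Q .$$
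Then $U^Q=U$. If $T^m$ has order prime to $p$, then $ST^mS^{-1}=U^m$. So it suffices to show that $U$ is $p$-integral.

Let $\mathcal O$ be the localization of $\mathbb Z[\zeta_N]$ at a prime above $p$, with uniformizer $\pi$. Its residue field is generated by $\zeta_{N_{p'}}$, so $a^Q\equiv a\pmod\pi$ for all $a\in\mathcal O$. By (F2), the matrices $U$ and $WL_VW^{-1}$ have entries in $\mathbb Q(\zeta_N)$.

*A congruence.* Apply (F5′) with $m=Q$. Each eigenvalue $\lambda$ of $R$ satisfies $\lambda^Q=\theta_Y/\theta_X$. Therefore $\lambda\,(\theta_X/\theta_Y)^Q$ is a root of unity of $p$-power order.

It follows that $(WL_VW^{-1})_{XY}$ is a sum of $(L_V^Q)_{XY}$ roots of unity of $p$-power order. Each of these is $1$ modulo every prime above $p$. Thus $WL_VW^{-1}$ has entries in $\mathcal O$ and is congruent to $L_V^Q$ modulo $\pi$. Since the $L_V$ commute and $Q$ is a power of $p$,
$$WAW^{-1}\equiv A^Q\pmod\pi\qquad\text{for every }A\in\textstyle\sum_V\mathcal O\,L_V. \tag{1}$$

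*A commutation relation.* Modulo $N_p$, the matrix $\mathfrak s\mathfrak t^Q\mathfrak s^{-1}$ is the identity. Modulo $N_{p'}$, it equals
$$\mathfrak s\mathfrak t\mathfrak s^{-1}=\begin{pmatrix}1&0\\-1&1\end{pmatrix}=(\mathfrak t\mathfrak s\mathfrak t)^{-1}.$$
So it commutes with $\mathfrak t^Q\mathfrak s\mathfrak t^Q$ modulo $N$. By (F2), $WUW^{-1}=\omega U$ for a scalar $\omega$. Since $U^N=1$, this scalar is a root of unity.

*Conclusion.* Suppose $U$ has an entry outside $\mathcal O$. Choose $j\ge1$ so that $A=\pi^jU$ has entries in $\mathcal O$ and $A\not\equiv0\pmod\pi$. By (F1), $A$ is a linear combination of the $L_V$, and the coefficient of $L_V$ is $A_{V\mathbf 1}\in\mathcal O$. Now (1) gives
$$\omega A=WAW^{-1}\equiv A^Q=\pi^{j(Q-1)}A\equiv0\pmod\pi,$$
a contradiction. ∎

## 4. A lemma on Gauss sums

**Lemma 1.** *Let $\mathcal D$ be a modular category with all $d_X>0$. If $|\tau_2(\mathcal D)|=|\tau_1(\mathcal D)|$, then $\dim\mathcal D\in\mathbb Q$.*

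*Proof.* Put $P=ST^2S$. The hypothesis says that $|P_{\mathbf 1\mathbf 1}|^2=s_{\mathbf 1}^2$. By (F5′) and (F1), the number
$$\nu(V)=(ST^2L_VT^{-2}S^{-1})_{\mathbf 1\mathbf 1}=\sum_Z|P_{\mathbf 1Z}|^2\,\overline{S_{VZ}}/s_Z \tag{2}$$
is $\pm1$ if $V$ is self-dual and $0$ otherwise. This is Bantay's formula for the second indicator. Unitarity of $S$ gives
$$\sum_Vd_V\nu(V)=|P_{\mathbf 1\mathbf 1}|^2/s_{\mathbf 1}^2=1.$$
Square this identity and reduce modulo $2$. The objects that are not self-dual come in pairs of equal dimension, so
$$1\equiv\sum_{V\cong V^*}d_V^2\equiv\dim\mathcal D\pmod 2.$$
By (F4), $N$ is odd.

Choose $\sigma$ with $\sigma(\zeta_N)=\zeta_N^2$. By (F3),
$$\sigma(P_{\mathbf 1Z})=\sum_XS_{\mathbf 1,\hat\sigma X}\,\theta_X^4\,S_{\hat\sigma X,Z}=\theta_{\hat\sigma\mathbf 1}^{-1}(STS)_{\mathbf 1Z}.$$
Hence $\sigma(|P_{\mathbf 1Z}|^2)=s_Z^2$ for all $Z$.

Taking $Z=\mathbf 1$ shows that $\sigma$ fixes $\dim\mathcal D=\sum d_Z^2$. The $d_Z$ are Frobenius–Perron dimensions, so $|\sigma(d_Z)|\le d_Z$. Therefore $\sigma$ fixes every $d_Z^2$, and so every $s_Z^2$. Thus $|P_{\mathbf 1Z}|^2=s_Z^2$, and (2) gives $\nu(V)=0$ for $V\ne\mathbf 1$. So $\mathbf 1$ is the only self-dual simple object.

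For any automorphism $\kappa$ of $\mathbb Q^{\rm ab}$, row $\hat\kappa\mathbf 1$ of $S$ is real by (F3). So $\hat\kappa\mathbf 1$ is self-dual, and hence equals $\mathbf 1$. Therefore every $\kappa$ fixes $s_{\mathbf 1}^2=1/\dim\mathcal D$. ∎

## 5. Commensurable categories and their centers

Let $\mathcal C$ be commensurable of rank $r$. A quantity is *bounded* if it is at most a computable function of $r$. A *finite list* is a finite set computable from $r$.

If $\operatorname{FPdim}\mathcal C\in\mathbb Z$, it is bounded, by Landau's argument applied to the class equation [ENO, Proposition 8.38 and its proof]. So assume that $\operatorname{FPdim}\mathcal C$ is irrational.

We may assume that $\mathcal C$ is spherical. Indeed, its sphericalization has two simple objects of Frobenius–Perron dimension $\operatorname{FPdim}V$ for each simple $V\in\mathcal C$, and no others [ENO, Remark 3.1 and Proposition 5.14].

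### 5.1. Dimensions

Write $d_V=\operatorname{FPdim}V$. Let $M$ be the set of simple objects of irrational dimension. Fix $V_0\in M$ and put $d=d_{V_0}$. For any object $X$, write
$$\operatorname{FPdim}X=a(X)+b(X),$$
where $b(X)\in\mathbb Q_{\ge0}\,d$ is the contribution of the summands in $M$, and $a(X)\in\mathbb Z_{\ge0}$ is the contribution of the others.

The numbers $1$ and $d$ are linearly independent over $\mathbb Q$. Hence the simple objects outside $M$ span a fusion subcategory $\mathcal C_0$, and tensoring with $\mathcal C_0$ preserves the span of $M$. The integer $\delta=\operatorname{FPdim}\mathcal C_0$ is bounded, by the integral case.

Since $d^2\in\mathbb Q+\mathbb Qd$, the field $K=\mathbb Q(d)$ is real quadratic. Write $x\mapsto x'$ for its conjugation, and put $\epsilon=-d/d'$. Then $\epsilon\epsilon'=1$, and $d_V'=-d_V/\epsilon$ for all $V\in M$.

Distinct characters of a fusion ring are orthogonal, so $\sum_Vd_Vd_V'=0$. This gives
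$$\sum_{V\in M}d_V^2=\delta\epsilon,\qquad \operatorname{FPdim}\mathcal C=\delta(1+\epsilon). \tag{3}$$
The ratio $\operatorname{FPdim}\mathcal C/\operatorname{FPdim}\mathcal C_0$ is an algebraic integer [ENO, Proposition 8.15]. So $\epsilon$ is a positive irrational unit of norm $1$. Since $|d'|\le d$, we have $\epsilon>1$.

For $V,W\in M$, solving $d_Vd_W=a(W\otimes V^*)+b(W\otimes V^*)$ together with its conjugate gives
$$d_Vd_W=\epsilon\;a(W\otimes V^*)=\epsilon\sum_{X\in\mathcal C_0}d_X\,[X\otimes V:W]. \tag{4}$$
Since $[X\otimes V:V]\le d_X$, it follows that
$$d_V^2=c_V\,\epsilon\quad\text{with }c_V\in\{1,\dots,\delta\}\qquad(V\in M). \tag{5}$$

The next lemma is due to Thornton in the generalized near-group case; see [S1, Lemma 3.1].

**Lemma 2.** *A Galois conjugate of $\mathcal C$ is pseudo-unitary.*

*Proof.* The category $\mathcal C_0$ is pseudo-unitary [ENO, Proposition 8.24], so $\dim X=\pm d_X$ for simple $X\in\mathcal C_0$. For $V\in M$, take the categorical dimension of $\sum_{X\in\mathcal C_0}(\dim X)\,X\otimes V$. By (4),
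$$\delta\,|\dim V|\le\frac{d_V}{\epsilon}\sum_{W\in M}d_W\,|\dim W| .$$
By (3), this says that each ratio $|\dim V|/d_V$ is at most the average of these ratios with weights $d_W^2$. So all the ratios are equal.

Thus the $\dim V$ with $V\in M$ are rational multiples of $e=\dim V_0$, and $[\mathbb Q(e):\mathbb Q]\le2$. The ratio $\dim\mathcal C/\operatorname{FPdim}\mathcal C$ is the dimension of an object of $\mathcal Z(\mathcal C)$ [O2, Theorem 2.13]. It is therefore an algebraic integer in $\mathbb Q(e)$. In particular $\operatorname{FPdim}\mathcal C\in\mathbb Q(e)$, so $\mathbb Q(e)=K$.

The argument for (3) now gives $\dim\mathcal C=\delta(1+\epsilon_1)$, where $\epsilon_1=-e/e'>0$ has norm $1$. The algebraic integer $(1+\epsilon_1)/(1+\epsilon)$ has norm at least $1$, so
$$\epsilon_1+\epsilon_1^{-1}\ge\epsilon+\epsilon^{-1}.$$
After Galois conjugation we may therefore assume that $\epsilon_1\ge\epsilon$. But $\dim\mathcal C\le\operatorname{FPdim}\mathcal C$ always holds [ENO, Proposition 8.21], so we have equality. ∎

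From now on $\mathcal C$ is pseudo-unitary, with the spherical structure for which $\dim V=d_V$ [ENO, Proposition 8.23]. Let $\eta>1$ generate the group of positive units of norm $1$ in $K$, and write
$$\epsilon=\eta^t,\qquad t\ge1 .$$
By (3), Theorem B will follow once we bound $\eta$ and $t$.

### 5.2. The center

From now on $S$, $T$ and $N$ refer to $\mathcal Z(\mathcal C)$. For a simple object $Z$ of the center, put $a_Z=a(F(Z))$ and $b_Z=b(F(Z))$. Then
$$s_Z=\frac{a_Z+b_Z}{\delta(1+\epsilon)},\qquad s_Z'=\frac{a_Z\epsilon-b_Z}{\delta(1+\epsilon)},\qquad s_Z+s_Z'=\frac{a_Z}{\delta}. \tag{6}$$

Fix an automorphism $\sigma$ of $\mathbb Q^{\rm ab}$ that is nontrivial on $K$, and put $Y=\hat\sigma\mathbf 1$. By (F3), $\theta_Y=1$, and the vector $s'=(s_Z')_Z$ is column $Y$ of $S$ up to sign. Since $s_{\mathbf 1}'=\epsilon s_{\mathbf 1}$, we have $Y\neq\mathbf 1$. So $s$ and $s'$ are orthonormal, and (6) gives
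$$\sum_Za_Z^2=2\delta^2. \tag{7}$$

Call $Z$ *exceptional* if $a_Z>0$, and *ordinary* otherwise. By (7) there are at most $2\delta^2$ exceptional objects.

By (6), $Z$ is exceptional exactly when $s_Z$ has nonzero trace. So every Galois permutation preserves the exceptional objects. If $Z$ is exceptional, then by (F3) the powers $\theta_Z^{l^2}$ with $l$ prime to $N$ take at most $2\delta^2$ values. Hence *the twists of exceptional objects have bounded order*.

Write $K=\mathbb Q(\sqrt\Delta)$ with $\Delta$ a squarefree integer. If $Z$ is ordinary, then $1/s_Z$ is a positive algebraic integer of trace zero. So
$$s_Z=-s_Z'=\frac1{n_Z\sqrt\Delta},\qquad n_Z\in\mathbb Z_{\ge1}. \tag{8}$$

If $Z$ is exceptional, taking traces in $s_Z'=\pm s_{\hat\sigma Z}$ shows that the sign is $+$. Therefore
$$a_{\hat\sigma Z}=a_Z,\qquad \sigma(S_{ZW})=S_{\hat\sigma Z,W}\quad\text{for all }W. \tag{9}$$
In particular $s_Z'>0$. The ratio $s_Z'/s_Z=\pm S_{YZ}/s_Z$ is then a positive algebraic integer of norm $1$. So it equals $\eta^{t_Z}$ for an integer $t_Z$, and
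$$s_Z=\frac{a_Z}{\delta(1+\eta^{t_Z})},\qquad t_{\hat\sigma Z}=-t_Z. \tag{10}$$
Comparison with (6) gives $t_Z\le t$, with equality exactly when $b_Z=0$. Hence also $t_Z\ge -t$.

Let $\mathcal B\subset\mathcal Z(\mathcal C)$ be the fusion subcategory of objects $X$ with $F(X)\in\mathcal C_0$. Its simple objects are exactly the exceptional objects with $t_X=t$. They satisfy $d_X=a_X$, so $\dim\mathcal B$ is an integer at most $2\delta^2$. Their images under $\hat\sigma$ are exactly the exceptional objects with $t_X=-t$.

## 6. Proof of Theorem B

### Step 1. The field $K$ lies in a finite list

A sharper conductor bound is [S2, Theorem 5.1]. The following short argument is enough here.

Let $\chi$ be the quadratic character of $K\subset\mathbb Q(\zeta_N)$, with conductor $\mathfrak f$. Since $\tau_1=\dim\mathcal C$, we have $s_{\mathbf 1}=\sum_Zs_Z^2\theta_Z$. By (F3), the automorphism $\zeta_N\mapsto\zeta_N^l$ sends this sum to $\sum_Zs_Z^2\theta_Z^{\bar l}$, where $l\bar l\equiv1\pmod N$.

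Multiply by $\chi(l)$ and average over $l\in(\mathbb Z/N)^\times$. For any $N$-th root of unity $\theta$, the standard evaluation of Gauss sums bounds the average of $\chi(l)\theta^{\bar l}$ in absolute value by $\sqrt{\mathfrak f}/\varphi(\mathfrak f)$. Since $\sum s_Z^2=1$,
$$\frac{\sqrt{\mathfrak f}}{\varphi(\mathfrak f)}\ \ge\ \frac{s_{\mathbf 1}'-s_{\mathbf 1}}2=\frac1{2\delta}\cdot\frac{\epsilon-1}{\epsilon+1}\ \ge\ \frac1{2\sqrt5\,\delta}.$$
The last inequality uses $\epsilon\ge(3+\sqrt5)/2$. So $\mathfrak f$ is bounded, and $K$ and $\eta$ lie in finite lists. It remains to bound $t$.

### Step 2. A sparse projection

Call a simple object of the center *odd* or *even* according to the parity of the order of its twist. Let $\Pi$ be the diagonal projection onto the odd objects, and put
$$H=S\,\Pi\,S^{-1}.$$
This is an orthogonal projection. Since $\theta_{\mathbf 1}=\theta_Y=1$, we have $Hs=s$ and $Hs'=s'$.

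**Lemma 3.** *There is a bounded integer $v\ge0$ such that $2^vH$ has integer entries. Each row of $H$ has at most $4^v$ nonzero entries.*

*Proof.* Galois permutations preserve the set of odd objects. So the entries $H_{XW}=\sum_{Z\text{ odd}}S_{XZ}\overline{S_{WZ}}$ are rational, by (F3).

Write $N=N_2N_{2'}$. Then
$$H=\frac1{N_2}\sum_{j=1}^{N_2}S\,T^{jN_{2'}}S^{-1}.$$
By Theorem C, $H$ is $p$-integral for every odd prime $p$. So its entries lie in $\mathbb Z[1/2]$.

By (F2), the entries of $(\dim\mathcal C)^2H$ are algebraic integers. Since $\dim\mathcal C=\delta(1+\eta^t)$, it suffices to bound the power of $2$ dividing the norm of $1+\eta^t$, independently of $t$.

- Suppose $4\mid t$. The norm is $(u^2-2)^2$, where $u=\eta^{t/4}+\eta^{-t/4}\in\mathbb Z$. This is not divisible by $8$.
- Suppose $4\nmid t$. Let $\mathfrak p$ be a prime of $K$ above $2$ with $\mathfrak p^j\mid1+\eta^t$. The group $(\mathcal O_K/\mathfrak p^j)^\times$ has order $2^i$ or $3\cdot2^i$ for some $i$. The order of $\eta$ in this group divides $2t$, so it divides $12$. Thus $\mathfrak p^j\mid\eta^{12}-1$, which bounds $j$.

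This proves the first assertion. The second follows because each row of an orthogonal projection has Euclidean norm at most $1$. ∎

### Step 3. A gap argument

For an integer $h\ge1$, define an integer vector $x^h$ by
$$x^h_Z=\begin{cases}\operatorname{sgn}(t_Z)\,a_Z&\text{if $Z$ is exceptional and }|t_Z|>h,\\0&\text{otherwise.}\end{cases}$$

**Lemma 4.** *There is a bounded $h\ge1$ with $Hx^h=x^h$.*

*Proof.* Put $z=s'-s$. Then $(1-H)z=0$, and every entry of $z$ lies in $\mathbb Q\sqrt\Delta$. By (8) and (10),
$$z_Z=-\frac2{n_Z\sqrt\Delta}\quad(Z\text{ ordinary}),\qquad z_Z=\frac{a_Z}\delta\cdot\frac{\eta^{t_Z}-1}{\eta^{t_Z}+1}\quad(Z\text{ exceptional}).$$
For exceptional $Z$ put $n_Z=|t_Z|$. In both cases,
$$|z_Z-x^h_Z/\delta|\le 2/n_Z\qquad\text{whenever }n_Z>h. \tag{11}$$

Let $J$ consist of the exceptional objects together with all $Z$ such that $H_{XZ}\ne0$ for some exceptional $X$. By Lemma 3, $|J|$ is bounded.

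Suppose that $h^+>h$ and that no $n_Z$ with $Z\in J$ lies in the interval $(h,h^+]$. Let $X$ be exceptional. Row $X$ of the equation $(1-H)z=0$, together with (11), gives
$$|u_X+w_X|\le\frac{2|J|}{h^+}, \tag{12}$$
where
$$u_X=\frac{((1-H)x^h)_X}{\delta}\in\mathbb Q,\qquad w_X=\sum_{Z\in J,\ n_Z\le h}(1-H)_{XZ}\,z_Z\in\mathbb Q\sqrt\Delta .$$

By Lemma 3, the pair $(u_X,w_X)$ lies in a finite set computable from $r$ and $h$. We can therefore choose $h^+$, computably in $r$ and $h$, so large that (12) forces $u_X+w_X=0$. Since $\mathbb Q\cap\mathbb Q\sqrt\Delta=0$, this gives $u_X=0$ for every exceptional $X$.

The vector $x^h$ is supported on exceptional objects, so $\langle(1-H)x^h,x^h\rangle=0$. As $1-H$ is an orthogonal projection, $Hx^h=x^h$.

Finally, put $h_0=1$ and $h_{i+1}=h_i^+$. Among the $|J|+1$ disjoint intervals $(h_i,h_{i+1}]$ with $0\le i\le|J|$, one contains no $n_Z$ with $Z\in J$. Take $h=h_i$ for that interval. ∎

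Fix this $h$ and write $x=x^h$. We will derive a contradiction when $t$ is large, meaning larger than a suitable computable function of $r$. In particular, assume $t>h$.

### Step 4. A primitive prime

We use Schinzel's theorem [Sc] in the following form. If $\eta$ is an algebraic unit that is not a root of unity, then for every $n$ beyond an effectively computable bound there is a prime ideal of $\mathbb Q(\eta)$ modulo which $\eta$ has order exactly $n$.

For large $t$, choose such a prime ideal for $n=2t$, and let $q$ be the rational prime below it. Since $\eta'=\eta^{-1}$, the order of $\eta$ is $2t$ modulo every prime above $q$. Also $2t\le q^2-1$, so $q$ is large when $t$ is large. Assume $q>2\delta^2$.

For $q$-integral algebraic numbers, write $\equiv$ for congruence modulo *every* prime above $q$. This relation is preserved by Galois automorphisms, including complex conjugation. We have
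$$\epsilon\equiv-1,\qquad 1+\eta^j\text{ is prime to }q\text{ for }|j|<t. \tag{13}$$

Let $\mathcal B'$ be the Müger centralizer of $\mathcal B$ in $\mathcal Z(\mathcal C)$. By [M, Lemma 2.13 and Theorem 3.2], we have $\mathcal B''=\mathcal B$ and $\dim\mathcal B\cdot\dim\mathcal B'=(\dim\mathcal C)^2$, and
$$\sum_{X\in\mathcal B}d_XS_{XZ}=\begin{cases}\dim\mathcal B\cdot s_Z&\text{if }Z\in\mathcal B',\\0&\text{otherwise.}\end{cases} \tag{14}$$
The $d_X$ in this sum are integers. So (14) and (F3) show that every Galois permutation preserves the simple objects of $\mathcal B'$.

**Lemma 5.** *If $Z\in\mathcal B'$ is even, then $s_Z$ is $q$-integral. Moreover, every simple object of $\mathcal E=\mathcal B\cap\mathcal B'$ has twist $1$.*

*Proof.* Since $Hx=x$, the vector $S^{-1}x$ vanishes at even objects. So does its complex conjugate $Sx$.

Let $Z\in\mathcal B'$ be even. In $(Sx)_Z$, evaluate the terms with $t_X=\pm t$ using (14) and (9). This gives
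$$0=\dim\mathcal B\cdot(s_Z-s_Z')+\sum_{\substack{X\text{ exceptional}\\ |t_X|<t}}x_X\,S_{XZ}.$$
In the last sum each $s_X$ is $q$-integral, by (10) and (13). By (F1), so is $S_{XZ}=s_X\cdot(S_{XZ}/s_X)$. Hence $s_Z-s_Z'$ is $q$-integral. So is $s_Z+s_Z'=a_Z/\delta$, and the first assertion follows.

The category $\mathcal E$ is symmetric, so its twists are $\pm1$. For simple $Z\in\mathcal E$, the number $s_Z=a_Z/(\delta(1+\epsilon))$ is not $q$-integral, by (13). So $Z$ is odd, and $\theta_Z=1$. ∎

### Step 5. Two Gauss sums

For $j=1,2$ put
$$G_j=\sum_{Z\in\mathcal B'}s_Z^2\theta_Z^j,\qquad g_j=\dim\mathcal B\cdot\dim\mathcal C\cdot G_j .$$
Using (14), the identity $d_Z=\sum_Vd_V[F(Z):V]$, and (F5), we get
$$g_j=\sum_{X\in\mathcal B}\ \sum_{V\in\mathcal C}d_X\,d_V\,\nu_j^X(V).$$

For $X\in\mathcal B$ and $j\le2$, the space $\operatorname{Hom}(F(X),V^{\otimes j})$ has dimension at most $d_X$. It is zero when $j=1$ and $V\in M$. The twist $\theta_X$ has bounded order. So each $\nu_j^X(V)$ is a sum of boundedly many roots of unity of bounded order.

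The $d_V$ with $V\in\mathcal C_0$ are bounded integers. The ratios $d_V/d$ with $V\in M$ lie in a finite list, by (5). We conclude that
$$g_2=\alpha+\beta d,$$
where *$\alpha$, $\beta$ and also $g_1$ lie in a finite list of cyclotomic numbers*. For large $t$ these numbers are $q$-integral.

Choose an odd integer $l$ that is congruent to $2$ modulo $N_{2'}$. Let $\kappa$ be an automorphism of $\mathbb Q^{\rm ab}$ with $\kappa(\zeta_N)=\zeta_N^l$. Since $\hat\kappa$ preserves $\mathcal B'$, (F3) gives
$$\kappa(G_2)-G_1=\sum_{Z\in\mathcal B'}s_{\hat\kappa Z}^2\,\bigl(\theta_Z^{2l}-\theta_Z^{l^2}\bigr).$$
The terms with $Z$ odd vanish. The other terms are $q$-integral by Lemma 5. So $G_2-\kappa^{-1}(G_1)$ is $q$-integral.

Multiply this difference by $\dim\mathcal B\cdot\delta(1+\epsilon)$, which is $\equiv0$. We get
$$g_2\equiv\frac{1+\epsilon}{1+\kappa^{-1}(\epsilon)}\;\kappa^{-1}(g_1).$$
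The fraction is $1$ or $\epsilon$. By (13), therefore,
$$\alpha+\beta d\equiv\gamma,\qquad\text{where }\gamma=\pm\kappa^{-1}(g_1).$$
The number $\gamma$ also lies in a finite list.

Multiply the congruence $\beta d\equiv\gamma-\alpha$ by its complex conjugate. With $c=c_{V_0}\in\{1,\dots,\delta\}$, equations (5) and (13) give $d^2\equiv-c$. Hence
$$|\gamma-\alpha|^2+c\,|\beta|^2\equiv0 .$$
The left side lies in a finite list, so for large $q$ it is zero. Thus $\beta=0$ and $\alpha=\gamma$. That is,
$$g_2=\pm\kappa^{-1}(g_1). \tag{15}$$

### Step 6. The contradiction

The Müger center of $\mathcal B'$ is $\mathcal E$. It has positive dimensions, and trivial twists by Lemma 5. So $\mathcal B'$ has a modularization [B]. This is a modular category $\mathcal D$ with positive dimensions and $\dim\mathcal D=\dim\mathcal B'/\dim\mathcal E$, together with a surjective ribbon functor $\mathcal B'\to\mathcal D$.

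This functor sends $\sum_{Z\in\mathcal B'}d_Z\,Z$ to $\dim\mathcal E\cdot\sum_{W\in\mathcal D}d_W\,W$ [ENO, Proposition 8.8]. Taking the trace of $\theta^j$ gives
$$\tau_j(\mathcal D)=(\dim\mathcal C)^2\,G_j/\dim\mathcal E.$$
With the integer $\mu=\dim\mathcal B\cdot\dim\mathcal E$, we obtain
$$\dim\mathcal D=\frac{(\dim\mathcal C)^2}{\mu},\qquad \tau_j(\mathcal D)=\frac{g_j\,\dim\mathcal C}{\mu}\quad(j=1,2).$$

The identity $|\tau_1(\mathcal D)|^2=\dim\mathcal D$ gives $|g_1|^2=\mu$. By (15), $|g_2|^2=\kappa^{-1}(\mu)=\mu$. So $|\tau_2(\mathcal D)|=|\tau_1(\mathcal D)|$, and Lemma 1 shows that $(\dim\mathcal C)^2$ is rational.

But the conjugate of $(\dim\mathcal C)^2=\delta^2(1+\epsilon)^2$ is $\epsilon^{-2}(\dim\mathcal C)^2$, and $\epsilon>1$. This is a contradiction.

Hence $t$ is bounded, and so is $\operatorname{FPdim}\mathcal C=\delta(1+\eta^t)$. This proves Theorem B, and with it Theorem A. ∎

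## References

- **[B]** A. Bruguières, *Catégories prémodulaires, modularisations et invariants des variétés de dimension 3*, Math. Ann. 316 (2000).
- **[BNRW]** P. Bruillard, S.-H. Ng, E. Rowell, Z. Wang, *Rank-finiteness for modular categories*, J. Amer. Math. Soc. 29 (2016).
- **[CG]** A. Coste, T. Gannon, *Remarks on Galois symmetry in rational conformal field theories*, Phys. Lett. B 323 (1994).
- **[DLN]** C. Dong, X. Lin, S.-H. Ng, *Congruence property in conformal field theory*, Algebra Number Theory 9 (2015).
- **[DPP]** J. Dong, S. Palcoux, A. Plessis, *Classifying Grothendieck rings of pivotal fusion categories of rank four*, arXiv:2609.33272.
- **[EGNO]** P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, Amer. Math. Soc., 2015.
- **[ENO]** P. Etingof, D. Nikshych, V. Ostrik, *On fusion categories*, Ann. of Math. 162 (2005).
- **[JMNR]** C. Jones, S. Morrison, D. Nikshych, E. Rowell, *Rank-finiteness for G-crossed braided fusion categories*, Transform. Groups 26 (2021).
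- **[KSZ]** Y. Kashina, Y. Sommerhäuser, Y. Zhu, *On higher Frobenius–Schur indicators*, Mem. Amer. Math. Soc. 181 (2006).
- **[L]** H. Larson, *Pseudo-unitary non-self-dual fusion categories of rank 4*, J. Algebra 415 (2014).
- **[M]** M. Müger, *On the structure of modular categories*, Proc. London Math. Soc. 87 (2003).
- **[MY]** Y. Meng, Z. Yu, *The multiplicity bound for near-group fusion categories of type $\mathbb Z/4\mathbb Z+k$*, arXiv:2611.12191.
- **[NS]** S.-H. Ng, P. Schauenburg, *Congruence subgroups and generalized Frobenius–Schur indicators*, Comm. Math. Phys. 300 (2010).
- **[O1]** V. Ostrik, *Fusion categories of rank 2*, Math. Res. Lett. 10 (2003).
- **[O2]** V. Ostrik, *Pivotal fusion categories of rank 3*, Mosc. Math. J. 15 (2015).
- **[RW]** D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms I*, arXiv:2609.21892.
- **[S1]** A. Schopieray, *Categorification of integral group rings extended by one dimension*, arXiv preprint, August 2022.
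- **[S2]** A. Schopieray, *The dimension block of a spherical fusion category*, arXiv:2609.35287.
- **[Sc]** A. Schinzel, *Primitive divisors of the expression $A^n-B^n$ in algebraic number fields*, J. Reine Angew. Math. 268/269 (1974).
- **[Sh]** K. Shimizu, *Some computations of Frobenius–Schur indicators of the regular representations of Hopf algebras*, arXiv:1002.4086.
- **[SWY]** A. Schopieray, Y. Wang, Z. Yu, *Stretched near-groups*, arXiv:2611.11240.
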